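\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\diag}{\mathrm{diag}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Subconvexity for $GL(n)\times GL(m)$ $L$-functions of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a cusp form $\Pi$ on $GL(n)$. We break the convexity bound for $L(\half,\Pi\times\pi)$ as $\pi$ runs over cusp forms on $GL(m)$ that are Steinberg at a large prime $q$ and unramified at all other primes. This is done for every $m\ge 3$, each for infinitely many $n$. It gives subconvexity for $L(\half,\Pi\times\mathrm{sym}^jf)$, for newforms $f$ of fixed weight and prime level, whenever $j\ge2$ and $n\ge10$ is a multiple of $2j$.
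\end{abstract}

\maketitle

\section{Introduction}

The subconvexity problem for $L$-functions of higher rank is least understood in the level aspect, and especially at prime level. In this paper we solve it for families of Rankin-Selberg $L$-functions of prime level in which both factors can have arbitrarily large rank.

Let $H_k^\star(q)$ be the set of newforms of even weight $k$, prime level $q$ and trivial nebentypus. Subconvexity for $L(\half,f)$, with $f\in H_k^\star(q)$, is due to Duke, Friedlander and Iwaniec \cite{dfi}. Kowalski, Michel and VanderKam \cite{kmv} treated the convolution of $f$ with a fixed $GL(2)$ form, and Michel and Venkatesh \cite{mv} settled both problems in general. Khan \cite{khan} moved to a fixed $GL(3)$ form $g$ and evaluated the mean of $L(\half,g\times f)L(\half,f)$ over $H_k^\star(q)$. For self-dual $g$ his formula recovers the convexity bound for this product, which Blomer and Khan \cite{bk} later improved by amplification. In all of these prime level families the varying form is Steinberg at $q$. We keep this feature and let both ranks grow. We prove

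\begin{theorem}\label{main}
Let $m\ge3$ and $n=b(m-1)+d$, where $b\ge1$, $d\ge b+3$ and $d\mid n$. Let $\Pi$ and $\pi$ be unitary cuspidal automorphic representations of $GL_n$ and $GL_m$ over $\Q$. Suppose that $\pi_q$ is an unramified twist of the Steinberg representation, and that $\pi$ is unramified at all other primes. Then
\begin{align}
L(\half,\Pi\times\pi)\ll q^{\frac{n(m-1)}{4}-\delta},
\end{align}
where $\delta>0$ depends only on $n$, and the implied constant depends only on $\Pi$ and $\pi_\infty$.
\end{theorem}

\noindent The conductor has order $q^{n(m-1)}$, so the bound is subconvex. Neither form need be self-dual or satisfy the Ramanujan conjecture. The number $\delta$ is effective but very small, and we do not compute it.

Subconvex bounds in higher rank began with the work of Li \cite{xqli}, Blomer \cite{blom} and Munshi \cite{mun1} on $GL(3)$. For $GL(3)\times GL(2)$ with both levels growing there is a result of Kumar, Munshi and Singh \cite{kms}. In arbitrary rank, Nelson \cite{nel} and Yang \cite{yang} treated archimedean aspects, Marshall \cite{mar} treated high powers of a fixed prime, and Hu and Nelson \cite{hn1,hn2} allowed the primes to vary. The last two papers require even depth and no conductor dropping, and Steinberg representations satisfy neither condition. The closest results with a varying $GL(3)$ form concern the degree $3$ function $L(s,\mathrm{sym}^2f)$. They are Munshi's preprint \cite{mun2} for prime level, and Mitra's paper \cite{mit} for certain forms of prime square level with nebentypus. We know of no earlier subconvex bound at Steinberg level for $L$-functions of unbounded degree. For the family $H_k^\star(q)$ we obtain the following.

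\begin{corollary}
Let $j\ge2$, let $n\ge10$ be a multiple of $2j$, and let $\Pi$ be a unitary cuspidal automorphic representation of $GL_n$ over $\Q$. For $q$ prime and $f\in H_k^\star(q)$ we have
\begin{align}
L(\half,\Pi\times\mathrm{sym}^jf)\ll_{\Pi,k}q^{\frac{nj}{4}-\delta}.
\end{align}
\end{corollary}
\proof
By Newton and Thorne \cite{nt}, $\mathrm{sym}^jf$ is cuspidal on $GL_{j+1}$. It is an unramified twist of Steinberg at $q$, it is unramified at other primes, and its component at infinity depends only on $j$ and $k$. Take $m=j+1$, $b=n/2j$ and $d=n/2$. Then $d-b\ge n/4>2$.
\endproof

The method does not reach $m=2$, so it gives no new bound for $L(\half,g\times f)$ itself. The sketch below explains this, as well as the condition on $n$.

{\it Notation.} We put
\begin{align}
l=n-d=b(m-1),\qquad r=bm,\qquad \nu=n/d,\qquad C=q^{n(m-1)}.
\end{align}
The hypotheses give $r\le n-3$ and $2\le\nu\le m$. We may assume that $q$ is large. The letter $\epsilon$ stands for a small positive number which may change from line to line. Implied constants may depend on $\Pi$, $\pi_\infty$ and $\epsilon$. Exponents written $O(1)$, and the positive numbers $\delta_1,\delta_2,\delta_3$, depend only on $n$. We choose a prime $p\in[q^\theta,2q^\theta]$, where $\theta=\theta(n)>0$ is so small that every quantity $p^{O(1)}$ below is less than $q^{1/10}$.

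\subsection{Sketch}

This outline ignores small powers of $q$. We study the $b$-th power of the $L$-function, or rather a product of $b$ shifts of it. This is the convolution of $\Pi$ with an Eisenstein series on $GL_r$, and we need cancellation in its coefficients at length $C^{b/2}=q^{nl/2}$.

We find a cusp form $F\in\Pi$, fixed by a parahoric subgroup at $q$, whose Fourier expansion has exactly this length. We view $F$ as a function on lattices with values in a representation of $GL_n(\F_q)$. Our sum becomes
\begin{align}
\int\sum_{\xi}\langle F,\Phi_\xi\rangle ,
\end{align}
where the integral is over lattices, $\xi$ runs over short lattice vectors, and $\Phi_\xi$ is a Fourier series built from $\pi$. The Cauchy-Schwarz inequality gives the convexity bound.

Automorphy on $GL_r$ and Poisson summation show that $\Phi_\xi$ is a sum of vectors fixed by groups of transvections $\{1+s\eta\xi:s\in\F_q\}$, where $\eta$ is a short dual vector orthogonal to $\xi$. This step needs $r\le n-3$. For $m=2$ we would have $\nu=2$ and $r=n$, which is why that case is excluded.

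An amplifier makes the number of $\xi$ large. If $F$ correlated with most of the $\Phi_\xi$, then a large part of it would be nearly fixed by many transvections. These either preserve an alternating form, or generate the unipotent radical of a mirabolic subgroup. A test vector at $p$ rules out the first possibility. The Rankin-Selberg method rules out the second.

Amplification comes from \cite{dfi}, and the use of test vectors follows \cite{mv}. Passing to a power of the $L$-function by means of an Eisenstein series is a device used in \cite{nel}. The last step is a non-concentration estimate for Hecke eigenfunctions in the spirit of \cite{bl,sv}. Its dichotomy is suggested by McLaughlin's classification \cite{mcl} of groups generated by transvections.

\subsection{Automorphic forms and $L$-functions}

Let $G=GL_n$, let $N$ be the upper unipotent subgroup, let $e_1,\dots,e_n$ be the standard row vectors, and let $P=\{g:e_ng=e_n\}$. The letter $\xi$ always denotes a row, and $\eta$ a column. Let $\psi$ be the standard character of $\Q\backslash\A$, and put $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in N$. For a prime $v$, let $K_v=G(\Z_v)$ and let $K_v(v^t)$ be the principal congruence subgroup. The groups $K_v$, $N(\Z_v)$ and $\Z_v$ have volume $1$. The same notation, with a subscript $r$ where needed, applies to $GL_r$.

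For functions transforming on the left under $N$ by $\psi$ we write, locally or globally,
\begin{align}
\langle V,V'\rangle_s=\int_{N\backslash G}V(g)\overline{V'(g)}\,|\det g|^s\,dg .
\end{align}
Let $W$ be in the Whittaker model of a generic unitary representation of $G(\Q_v)$. By Bernstein's theorem \cite{ber} there is a $G(\Q_v)$-invariant norm such that
\begin{align}\label{bern}
\int_{N\backslash G}|W(g)\beta(e_ng)|^2|\det g|\,dg=\|W\|^2\|\beta\|^2\qquad(\beta\in L^2(\Q_v^n)).
\end{align}
If $V$ is right $K_v(v^2)$-invariant and $V(uak)\neq0$ in Iwasawa coordinates, then $|a_i/a_{i+1}|\le v^2$ for all $i$. Hence, if also $e_ng\in\Z_v^n$ on the support of $V$,
\begin{align}\label{shift}
\langle V,V\rangle_{1+\epsilon}\le v^{n^2\epsilon}\langle V,V\rangle_1 .
\end{align}

Put $\vartheta=1/(n^2+1)$. At every place the exponents of $\Pi$ and $\pi$ are at most $\half-\vartheta$ in absolute value \cite{lrs,ms}. So their local Rankin-Selberg integrals converge absolutely for $\Re(s)>1-2\vartheta$ \cite{js}. By \cite{xnli} we have $L(1+\epsilon,\pi\times\tilde\pi)\ll q^\epsilon$. As a consequence the entire function $L(s,\Pi\times\pi)$ satisfies the convexity bound
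\begin{align}\label{convex}
L(s,\Pi\times\pi)\ll(1+|s|)^{O(1)}C^{\frac{1-\Re(s)}{2}+\epsilon}\qquad(0\le\Re(s)\le1).
\end{align}

Each point of $G(\Q)\backslash G(\A)$ has a representative $g=(g_\infty,k)$ with $k\in\prod_vK_v$, and we always use such a representative. The lattice $\Z^ng_\infty$ has covolume $|\det g|$. Let
\begin{align}
\mathcal G_Y=\{g\in G(\Q)\backslash G(\A):1\le Y|\det g|\le2\}.
\end{align}
Let $S$ consist of $\infty$ and the primes where $\Pi$ ramifies. We will use a cusp form $F\in\Pi$ with Whittaker function $W_F=\prod W_v$ of the following kind. For $v\in S$ the vector $W_v$ is independent of $q$. The vectors $W_p$ and $W_q$ have norm $1$ and are fixed by $K_p(p^2)$ and $K_q(q)$. All other $W_v$ are spherical with $W_v(1)=1$.

\begin{lemma}\label{mean}
For such $F$ and all $R,Y>0$ we have
\begin{align}
\int_{\mathcal G_Y}|F(g)|^2\,\#\{\xi\in\Z^n:0<|\xi g_\infty|\le RY^{-1/n}\}\,dg\ll q^\epsilon R^{n+\epsilon}.
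\end{align}
In particular $\int_{\mathcal G_Y}|F|^2\,dg\ll q^\epsilon$.
\end{lemma}
\proof
After a central translation we may assume $Y=R^n$. Let $\beta$ be the indicator function of the product of $\widehat\Z^n$ and the real unit ball. The integral is at most
\begin{align*}
Y^{1+\epsilon}\int_{P(\Q)\backslash G(\A)}|F(g)|^2\beta(e_ng)|\det g|^{1+\epsilon}dg .
\end{align*}
This unfolds to the same integral of $|W_F|^2$ over $N(\A)\backslash G(\A)$. The unramified places give a partial Euler product for $L(1+\epsilon,\Pi\times\tilde\Pi)$. The factors at $p$ and $q$ are $\ll q^\epsilon$ by (\ref{bern}) and (\ref{shift}). The last assertion follows from Minkowski's theorem.
\endproof

\subsection{Local functional equation}\label{locfe}

In this subsection and the next the rank $n$ is arbitrary. Let $\mathcal H=L^2(N(\Q_q)\backslash G(\Q_q),\psi)$, with inner product $\langle\,,\rangle_0$. The Whittaker-Plancherel formula (\cite[\S2.14]{bp}, see also \cite[Lemma 4.4]{lm}) states that
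\begin{align}\label{planch}
\|w\|^2=c_q\int\sum_W|\langle w,W\rangle_0|^2\,d\mu(\sigma).
\end{align}
Here $\sigma$ runs over the tempered dual, and $W$ over a basis of its Whittaker model which is orthonormal for (\ref{bern}). The constant $c_q$ comes from the normalization of Haar measures and is bounded above and below in terms of $n$. The measure $\mu$ is the usual Plancherel measure, so $\int\dim\sigma^{K'}d\mu(\sigma)=[K_q:K']$ for open subgroups $K'\subset K_q$.

Let $\rho$ be generic and unitary, and put $\widehat\beta(x)=\int\beta(y)\psi(yx)dy$ for a column $x$. Define two maps from the Hilbert space $\rho\otimes L^2(\Q_q^n)$ to $\mathcal H$ by
\begin{align}
\mathcal A_\rho(W\otimes\beta)(g)&=W(g)\,\beta(e_ng)\,|\det g|^{1/2},\\
\mathcal A'_\rho(W\otimes\beta)(g)&=W(g)\,\widehat\beta(g^{-1}e_1^T)\,|\det g|^{-1/2}.
\end{align}
Both are $K_q$-equivariant. The first is an isometry by (\ref{bern}). It is onto, because the Kirillov model of $\rho$ contains all smooth functions of compact support modulo $N$. The local functional equation \cite[Theorem 2.7]{jpss} at $s=\half$, where both of its sides converge absolutely, says that
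\begin{align}\label{fe}
\mathcal A'_\rho=\Gamma_\rho\mathcal A_\rho .
\end{align}
Here $\Gamma_\rho$ is the unitary operator which multiplies the $\sigma$-component in (\ref{planch}) by $\pm\gamma(\half,\rho\times\tilde\sigma,\psi)$. The sign is $+$ when the central characters are unramified.

Gamma factors are multiplicative under parabolic induction. Let $\St_i\chi$ denote the Steinberg representation of $GL_i$ twisted by an unramified character $\chi$. With $z=\chi\chi'(q)$, we have by \cite[\S8]{jpss}
\begin{align}\label{stein}
\begin{split}
\varepsilon(\half,\St_i\chi\times\St_j\chi',\psi)&=(-z)^{ij-\min(i,j)},\\
L(s,\St_i\chi\times\St_j\chi')&=\prod_{h=1}^{\min(i,j)}\big(1-zq^{-s-\frac{i+j}{2}+h}\big)^{-1}.
\end{split}
\end{align}

A tempered $\sigma$ with an Iwahori-fixed vector is induced from $\bigotimes\St_{d_i}\chi_i$ with $\chi_i$ unramified and unitary. Let $\lambda$ be the partition conjugate to $(d_i)$. Then $\sigma$ has a non-zero vector fixed by the parahoric subgroup with block sizes $\lambda'$ if and only if $\lambda'\le\lambda$ in the dominance order. This is read off from the $K_q(q)$-fixed vectors, which form the representation of $GL_n(\F_q)$ induced from Steinberg representations of sizes $d_i$. In particular, a vector fixed by a parahoric with at most $\nu$ blocks exists only if all $d_i\le\nu$.

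\subsection{Other prerequisites}

We need Howe vectors \cite{bar}, and include a proof of the properties that we use. Let $X$ be the matrix with entries $1$ just below the diagonal and $0$ elsewhere, so that $e_iX=e_{i-1}$. For a prime $v$ and $t\ge1$, define a character of $K_v(v^t)$ and a diagonal matrix by
\begin{align}
\chi_t(1+v^tA)=\psi(v^{-t}\,\mathrm{tr}(AX)),\qquad z_t=\diag(v^{-2t(n-i)})_{1\le i\le n}.
\end{align}

\begin{lemma}\label{howe}
The Whittaker model of an unramified generic representation of $G(\Q_v)$ contains a vector $W$ which transforms on the right by $\chi_t$ and has $W(z_t)=1$. It has the following properties.

(i) If $W(uak)\ne0$ in Iwasawa coordinates and $X'=kXk^{-1}$, then modulo $v^t$ we have $X'_{ji}\equiv0$ for $j>i+1$ and $X'_{i+1,i}\equiv v^{2t}a_i/a_{i+1}$.

(ii) If $W(g)\neq0$ and $e_ng\in e_n+v^t\Z_v^n$, then $g\in Nz_tK_v(v^t)$.

(iii) Any function on $G(\Q_v)$ which transforms on the right by $\chi_t$, and is left invariant under the unipotent radical of a standard maximal parabolic, vanishes when $e_ng\in e_n+v^t\Z_v^n$.
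\end{lemma}
\proof
Let $W^\circ$ be the normalized spherical vector, and let $W(g)$ be the average of $\overline{\chi_t(k)}W^\circ(gkz_t^{-1})$ over $k\in K_v(v^t)$. Write $k=uk'$ with $u$ upper unipotent and $k'$ lower triangular. Then $\psi(z_tuz_t^{-1})=\chi_t(k)$ and $z_tk'z_t^{-1}\in K_v$, so $W(z_t)=1$.

If $W(ak)\ne0$, then $\psi(aua^{-1})=\chi_t(k^{-1}uk)$ for all $u\in N\cap K_v(v^t)$. This is (i). For (ii) we may assume $g=uak$ with $a_n=1$ and $e_nk=e_n$. By (i), the last $j+1$ rows of $k$ span $e_n,e_nX,\dots,e_nX^j$ modulo $v^t$. So $k$ is upper triangular modulo $v^t$, and we may take $k\in K_v(v^t)$. Then (i) gives $a\in z_tK_v(v^t)$. For (iii), if the function is non-zero at $uak$, the argument for (i) shows that a lower left block of $X'$ vanishes modulo $v$. Then $e_nk$ is not a cyclic vector for $X$ modulo $v$, whereas $e_n$ is one.
\endproof

\section{Test vectors}

Let $\tau$ be the representation of $GL_r(\A)$ induced from $\bigotimes_{j=1}^b\tilde\pi\otimes|\det|^{-it_j}$, where $t_j=j/b$. Its local components are irreducible, unitary and generic. We realize $\tau$ by Eisenstein series. Their Whittaker coefficients are non-zero, because the values $L(1+it_i-it_j,\pi\times\tilde\pi)$ are finite for $i\ne j$ \cite{sha}.

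Embed $GL_r$ in the upper left corner of $G$. Let $U\subset N$ be the unipotent radical of the parabolic of type $(r,1,\dots,1)$. Let $V$ be a function on $G(\Q_v)$ transforming on the left under $N$ by $\psi$. We say that $V$ has {\it height at most $H$} if it is supported on $U\cdot GL_r\cdot\mathcal C$ for a compact set $\mathcal C$, and for each $c\in\mathcal C$ there is a finite decomposition
\begin{align}\label{decomp}
V(hc)=|\det h|^{\frac{n-r}{2}}\sum_iW'_i(h)\beta_i(e_rh)\qquad(h\in GL_r(\Q_v)),
\end{align}
with $W_i'$ in the Whittaker model of $\tau_v$ and $\beta_i$ Schwartz functions, such that
\begin{align}
\|c^{-1}(-x_1,\dots,-x_r,1,0,\dots,0)^T\|_v\le H\qquad\text{whenever }\widehat\beta_i(x)\neq0.
\end{align}
The norm is Euclidean at infinity and the maximum norm elsewhere. In this section we choose the $W_v$, together with functions $V_v$ of small height which correlate with them.

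\subsection{The prime $q$}

Let $\bar\imath\in\{1,\dots,\nu\}$ be the residue of $i$ modulo $\nu$. Define
\begin{align}
J=\{k\in K_q:k_{ij}\equiv0\bmod q\text{ whenever }\bar\imath<\bar\jmath\}.
\end{align}
This is a parahoric subgroup with $\nu$ blocks of size $d$. Define $a=\diag(a_1,\dots,a_n)$ by $a_n=1$, with $a_i/a_{i+1}=1$ if $\nu\mid i$ and $a_i/a_{i+1}=q^{-1}$ otherwise. Then
\begin{align}
a_1=q^{-l},\qquad D_q:=|\det a|=q^{nl/2}=C^{b/2}.
\end{align}
The character $\psi$ is trivial on $N\cap aJa^{-1}$. So there is a unit vector $w_n\in\mathcal H$, supported on $NaJ$, with $w_n(uak)=\psi(u)w_n(a)$. Define $w_r$ on $GL_r$ in the same way, using $J_r=J\cap GL_r$ and $\diag(a_1,\dots,a_r)$. Since $a_1=q^{-l}$, for both $w=w_n$ and $w=w_r$ we have that
\begin{align}\label{dualsupp}
g^{-1}e_1^T\text{ is integral whenever }w(q^{-l}g)\ne0.
\end{align}
Put $V_q=D_q^{-1/2}w_n$, so that $\langle V_q,V_q\rangle_1=1$.

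\begin{lemma}\label{oldvec}
There is a $J$-invariant unit vector $W_q$ in the Whittaker model of $\Pi_q$ such that $|\langle W_q,V_q\rangle_1|\ge\half$ and
\begin{align}\label{smallpiece}
\int_{N\backslash\mathcal R}|W_q(g)|^2|\det g|^{-1}dg\ll q^{-1}.
\end{align}
Here $\mathcal R$ is the set of $g=u\,\diag(y_1,\dots,y_n)\,k$ with $g^{-1}e_1^T$ integral and $|y_1/y_2|\le1$.
\end{lemma}
\proof
The representations $\sigma$ occurring in $w_n$ have $J$-fixed vectors, so $\lambda\ge(d,\dots,d)$. Suppose that the inequality is strict. Then $\sum\lambda_i^2\ge nd+2$, and $\sigma$ has a vector fixed by a parahoric of index $\ll q^{(n^2-\sum\lambda_i^2)/2}\le D_q/q$. So these $\sigma$ have Plancherel measure $\ll D_q/q$. By the Cauchy-Schwarz inequality and (\ref{bern}), $|\langle w_n,W\rangle_0|^2\le\|W\|^2/D_q$. Since $\dim\sigma^J\le n!$, these $\sigma$ contribute $O(q^{-1})$ to $\|w_n\|^2$.

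For the remaining $\sigma$, all $d_i$ equal $\nu$. Let $\omega_\sigma=\prod\chi_i^\nu$ be the central character. The Satake parameters of $\Pi_q$ and their inverses are at most $q^{1/2}$, and $n(\nu-1)/\nu=l$. So (\ref{stein}) gives
\begin{align}\label{stable}
\gamma(\half,\Pi_q\times\tilde\sigma,\psi)=\kappa\,\omega_\sigma(q)^{-l}+O(q^{-1/2}),
\end{align}
where $|\kappa|=1$ and $\kappa$ does not depend on $\sigma$. Therefore
\begin{align}\label{approx}
\|\Gamma_{\Pi_q}w_n-\kappa\,w_n(q^{-l}\,\cdot)\|\ll q^{-1/2}.
\end{align}

View $\mathcal A_{\Pi_q}^{-1}w_n$ as a $\Pi_q$-valued function on $\Q_q^n$. It is supported on $\Z_q^n$. By (\ref{fe}), (\ref{dualsupp}) and (\ref{approx}), its Fourier transform has norm $O(q^{-1/2})$ outside $\Z_q^n$. So it lies within $O(q^{-1/2})$ of its convolution with $1_{\Z_q^n}$. That convolution equals $W\otimes1_{\Z_q^n}$ for a $J$-invariant $W$. Put $W_q=W/\|W\|$.

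Now $\mathcal A_{\Pi_q}(W_q\otimes1_{\Z_q^n})$ is within $O(q^{-1/2})$ of $w_n$, which gives the first claim. Also $\mathcal A'_{\Pi_q}(W_q\otimes1_{\Z_q^n})$ is within $O(q^{-1/2})$ of $\kappa w_n(q^{-l}\,\cdot)$. The latter is supported where $|y_1/y_2|=q$, and this gives (\ref{smallpiece}).
\endproof

\begin{lemma}\label{flat}
There is a right $J$-invariant function $V_q^\flat$ of height at most $1$, supported where $e_ng\in\Z_q^n$, with $\langle V_q-V_q^\flat,V_q-V_q^\flat\rangle_1\ll q^{-1}$.
\end{lemma}
\proof
We apply section \ref{locfe} to $GL_r$. The group $J_r$ has at most $\nu$ blocks, so every $\sigma$ occurring in $w_r$ has all $d_i\le\nu\le m$. The representation $\tau_q$ is induced from $b$ unitary twists of $\St_m$. As $md_i-\min(m,d_i)=(m-1)d_i$ and $b(m-1)=l$, formula (\ref{stable}) holds with $\tau_q$ in place of $\Pi_q$, for all of these $\sigma$.

As before, $\mathcal A_{\tau_q}^{-1}w_r$ lies within $O(q^{-1/2})$ of its convolution with $1_{\Z_q^r}$. Let $\Lambda$ be the lattice of rows $y\in\Q_q^r$ such that $\sum_{i\le r}y_ik_{i,r+1}\in a_{r+1}\Z_q$ for all $k\in U\cap J$. It is $J_r$-stable and contains both $a_re_r$ and $\Z_q^r$. So the convolution is supported on $\Lambda$, and takes finitely many values. Approximate these by smooth vectors, average over $J_r$ and apply $\mathcal A_{\tau_q}$. We obtain a $J_r$-invariant finite sum
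\begin{align*}
w^\flat(h)=|\det h|^{1/2}\sum_iW_i'(h)\beta_i(e_rh),\qquad\|w_r-w^\flat\|\ll q^{-1/2},
\end{align*}
with $\beta_i$ supported on $\Lambda$ and $\widehat\beta_i$ supported on $\Z_q^r$.

Let $a'=\diag(1,\dots,1,a_{r+1},\dots,a_n)$. Given a $J_r$-invariant $w$ supported where $e_rh\in\Lambda$, define a function supported on $U\cdot GL_r\cdot a'J$ by
\begin{align*}
uha'k\mapsto\psi(u)|\det h|^{\frac{n-r-1}{2}}w(h).
\end{align*}
This is well defined, since $\psi$ is trivial on $U\cap(ha')J(ha')^{-1}$ when $e_rh\in\Lambda$. The resulting map is a constant multiple of an isometry from $\langle\,,\rangle_0$ to $\langle\,,\rangle_1$. It sends $w_r$ to a multiple of $V_q$. Scale it so that it sends $w_r$ to $V_q$, and let $V_q^\flat$ be the image of $w^\flat$. Taking $\mathcal C=a'J$ and noting that $|a_{r+1}|\ge1$, we see that the height is at most $1$.
\endproof

\subsection{The other places}

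\begin{lemma}\label{crude}
Let $v\ne q$ be a prime and $B>1$ a power of $v$. Suppose that $V$ is right $K_v(B)$-invariant and supported on $N\mathcal C$, where $\mathcal C=\{g:\|g\|,\|g^{-1}\|\le B\}$. Then $V$ has height at most $B^{O(1)}$. Each term $W_i'(h)\beta_i(e_rh)$ in (\ref{decomp}) can be taken to be a multiple of a right translate of $W(h)1_{e_r+v^t\Z_v^r}(e_rh)$, where $W$ is a Howe vector of $\tau_v$.
\end{lemma}
\proof
For $c\in\mathcal C$ put $f(h)=V(hc)|\det h|^{-(n-r)/2}$. It is right invariant under a congruence subgroup of level $B^{O(1)}$. It is supported on $N_r\Omega$, where $\Omega=\{h:\|h\|,\|h^{-1}\|\le B^{O(1)}\}$. Put $f_0(h)=f(h)/\mathrm{vol}\{u\in N_r:uh\in\Omega\}$ on $\Omega$, and $f_0=0$ elsewhere. Then $f(h)=\int_{N_r}f_0(uh)\overline{\psi(u)}du$. Moreover $f_0$ is left $K_v(v^t)$-invariant for some $v^t\le B^{O(1)}$.

Let $E(h)=W(hz_t)1_{e_r+v^t\Z_v^r}(e_rhz_t)$. By Lemma \ref{howe}(ii), $E$ is supported on $N_rB_t$, where $B_t\subset K_v(v^t)$ is an open subgroup of the lower triangular group, and $E(uk)=\psi(u)$ for $k\in B_t$. Hence
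\begin{align*}
\int f_0(x)E(hx^{-1})\,dx=\int f_0(y^{-1}h)E(y)\,dy
\end{align*}
is a positive constant times $f(h)$. The left side is a finite sum of translates of $E$ by elements of $\Omega$. The lemma follows.
\endproof

We now make the remaining choices.

{\it The prime $p$.} Let $W_p$ be the Howe vector of $\Pi_p$ with $t=1$, scaled to have norm $1$. Let $V_p(g)=W_p(g)$ if $e_ng\in\Z_p^{n-1}\times\Z_p^\times$, and $V_p(g)=0$ otherwise. Such rows are cyclic for $X$ modulo $p$. So on the support of $V_p$ all the $X'_{i+1,i}$ in Lemma \ref{howe}(i) are units, and $|\det g|=D_p:=p^{n(n-1)}$. By (\ref{bern}),
\begin{align}
\langle W_p,V_p\rangle_s=\langle V_p,V_p\rangle_s=(1-p^{-1})D_p^{s-1}.
\end{align}
The height is $p^{O(1)}$ by Lemma \ref{crude}.

{\it The primes in $S$.} Fix $W_v$ with $W_v(1)\ne0$. Let $V_v$ be its restriction to $NK_v(v^t)$, where $K_v(v^t)$ fixes $W_v$. Then $\langle W_v,V_v\rangle_s$ is a positive constant and the height is bounded.

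{\it The place $\infty$.} Fix a $K$-finite $W'$ in the Whittaker model of $\tau_\infty$, and a Schwartz function $\beta$ with $\widehat\beta$ compactly supported, such that $W'(1)\beta(e_r)\ne0$. Let $c$ run over the lower triangular matrices whose first $r$ rows are $e_1,\dots,e_r$. On the open cell put
\begin{align}
V_\infty(uhc)=\psi(u)|\det h|^{\frac{n-r}{2}}W'(h)\beta(e_rh)\phi(c)\qquad(u\in U),
\end{align}
where $\phi\ge0$ is a bump function near $1$. Choose $W_\infty$ so that its restriction to $P$ is a narrow bump at $1$ modulo $N$, and then take $\phi$ sufficiently narrow. This makes $\langle W_\infty,V_\infty\rangle_1\ne0$, and $|e_ng|\le2$ on the support of $V_\infty$. The height is bounded. The integral $\langle V_\infty,V_\infty\rangle_s$ converges for $\Re(s)>1-2\vartheta$, and by the Cauchy-Schwarz inequality so does $\langle W_\infty,V_\infty\rangle_s$.

{\it The remaining primes.} Let $W'$ be the normalized spherical vector of $\tau_v$. Let $V_v$ be supported on $U\cdot GL_r\cdot K_v$, with
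\begin{align}
V_v(uhk)=\psi(u)|\det h|^{\frac{n-r}{2}}W'(h)1_{\Z_v^r}(e_rh).
\end{align}
The height is at most $1$. The unramified computation \cite{js} gives
\begin{align}
\langle W_v,V_v\rangle_s=L_v(s):=\prod_{j=1}^bL_v(s+it_j,\Pi\times\pi),\qquad\langle V_v,V_v\rangle_s=L_v(s,\tau\times\tilde\tau).
\end{align}

{\it The amplifier.} Put $M=p^{2n^2}$. Let $\mathcal L$ be the set of primes $\ell>M^\vartheta$ outside $S\cup\{p,q\}$ which have a power $\hat\ell$ in $[M,2M)$. Let $V_\ell^*$ be the restriction of $W_\ell$ to the set where $e_ng\in\Z_\ell^n$ and $|\det g|=1/\hat\ell$. Its height is $p^{O(1)}$ by Lemma \ref{crude}. If $A(\cdot)\ge0$ denotes the Dirichlet coefficients of $L(s,\Pi\times\tilde\Pi)$, then
\begin{align}\label{amp}
\langle W_\ell,V^*_\ell\rangle_s=\langle V^*_\ell,V^*_\ell\rangle_s=A(\hat\ell)\hat\ell^{-s},\qquad\sum_{\ell\in\mathcal L}A(\hat\ell)\gg\frac{M}{\log M}.
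\end{align}
To see the lower bound, note that at unramified prime powers $A$ dominates the non-negative coefficients of $\log L(s,\Pi\times\tilde\Pi)$. These have sum $\gg M/\log M$ over $[M,2M)$, by non-vanishing on $\Re(s)=1$ \cite{sha} and the Wiener-Ikehara theorem. Each of them is $O(M^{1-2\vartheta})$, so the omitted primes contribute $O(M^{1-\vartheta})$.

\section{Spectral side}

The aim of this section is to reduce Theorem \ref{main} to the estimate (\ref{key}). Define
\begin{align}
V=\sum_{\ell\in\mathcal L}V_\ell^*\prod_{v\ne\ell}V_v ,
\end{align}
and define $V^\flat$ by replacing $V_q$ with $V_q^\flat$. We have
\begin{align}\label{norms}
\langle V,V\rangle_{1+\epsilon}+\langle V^\flat,V^\flat\rangle_{1+\epsilon}\ll q^\epsilon,\qquad\langle V-V^\flat,V-V^\flat\rangle_{1+\epsilon}\ll q^{-1+\epsilon}.
\end{align}
Indeed, $L(1+\epsilon,\tau\times\tilde\tau)\ll q^\epsilon$, and the factors at $p$ and $q$ are covered by (\ref{shift}) and Lemma \ref{flat}. If $A'$ denotes the coefficients of $L(s,\tau\times\tilde\tau)$, then $|\langle V_\ell^*,V_\ell\rangle_{1+\epsilon}|\le(A(\hat\ell)A'(\hat\ell))^{1/2}\hat\ell^{-1-\epsilon}$. Summed over $\ell$ this is $\ll q^\epsilon$, which takes care of the cross terms.

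For $\Re(s)>1$ our choices give
\begin{align}\label{euler}
Z(s):=\langle W_F,V\rangle_s=c\,Z_S(s)(D_pD_q)^{s-1}\mathcal M(s)\prod_{v\notin S\cup\{p,q\}}L_v(s),
\end{align}
where $1\ll|c|\le1$ and
\begin{align}
Z_S(s)=\prod_{v\in S}\langle W_v,V_v\rangle_s,\qquad\mathcal M(s)=\sum_{\ell\in\mathcal L}\frac{A(\hat\ell)}{\hat\ell^{s}L_\ell(s)}.
\end{align}
The function $Z_S$ is independent of $q$, is not identically zero, and is holomorphic and bounded for $1-\vartheta\le\Re(s)\le2$. In this strip the Euler factors omitted from (\ref{euler}) are bounded above and below, and $L_\ell(s)=1+O(\ell^{-\vartheta})$. So $\mathcal M(s)\ll M^{1-\Re(s)}q^\epsilon$. By (\ref{amp}) we also have $|\mathcal M(s)|\gg M^{1-\Re(s)}q^{-\epsilon}$ when $|\Im(s)|\le1$.

Fix a non-zero smooth function $0\le\omega\le1$ supported on $[1,2]$, and put $\widetilde\omega(z)=\int\omega(x)x^{-z-1}dx$. Define
\begin{align}\label{mellin}
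\begin{split}
I(Y)&=\int_{N(\A)\backslash G(\A)}W_F(g)\overline{V(g)}\,\omega(Y|\det g|)|\det g|\,dg\\
&=\frac{1}{2\pi i}\int_{(1+\epsilon)}\widetilde\omega(s-1)Y^{s-1}Z(s)\,ds,
\end{split}
\end{align}
and let $Y_0=M/D_p=p^{n^2+n}$. In sections \ref{sumsec} to \ref{part2} we show that
\begin{align}\label{key}
I(Y)\ll p^{-\delta_2}\qquad\text{for }Y_0/p\le Y\le pY_0.
\end{align}

\proof[Proof of Theorem \ref{main}, given (\ref{key})]
From (\ref{mellin}) we have $I(Y)\ll(qY)^\epsilon$. Moving the line of integration to $\Re(s)=1-\vartheta$, and using (\ref{convex}) and $D_q=C^{b/2}$, we also get $I(Y)\ll q^\epsilon(Y_0/Y)^\vartheta$. Let $\Re(s)=\sigma_0:=1-\vartheta/2$. By Mellin inversion,
\begin{align}
\widetilde\omega(s-1)Z(s)=\int_0^\infty I(Y)Y^{1-s}\frac{dY}{Y}\ll q^\epsilon Y_0^{\vartheta/2}\big(p^{-\vartheta/2}+p^{-\delta_2/2}\big).
\end{align}
Here we used the first bound for $Y<Y_0/p$ and the second for $Y>pY_0$. In between we used the geometric mean of the second bound and (\ref{key}).

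The product $\widetilde\omega(s-1)Z_S(s)$ is bounded away from zero for $\Im(s)$ in a subset of $[-1,1]$ of measure $1$. For those $s$, (\ref{euler}) gives
\begin{align}
\prod_{j=1}^b|L(s+it_j,\Pi\times\pi)|\ll C^{b(1-\sigma_0)/2}p^{-\delta_3}.
\end{align}
Consider $f(s)=e^{s^2}C^{(s-1)/2}L(s,\Pi\times\pi)$. By (\ref{convex}) it is $\ll q^\epsilon$ on the strip $0\le\Re(s)\le\sigma_0$. We have just seen that it is $\ll p^{-\delta_3/b}$ on a subset of $\sigma_0+i[-2,2]$ of measure at least $1/b$. The harmonic measure of this subset, seen from $\half$, is bounded below in terms of $n$. Since $\log|f|$ is subharmonic and $p\ge q^\theta$, we get $f(\half)\ll q^{-\delta}$.
\endproof

\section{Summation formula}\label{sumsec}

From now on $Y$ lies in the range (\ref{key}). Put
\begin{align}
\Phi(g)=\sum_{\gamma\in N(\Q)\backslash P(\Q)}V^\flat(\gamma g).
\end{align}
For a function $\varphi$ on $G(\A)$ which is right $K_q(q)$-invariant, let $\varphi[g]$ be the function $k\mapsto\varphi(gk)$ on $K_q$. It lies in $L^2(GL_n(\F_q))$, taken with the probability measure, and $GL_n(\F_q)$ acts on this space by left translation. For $\xi\in\Q^n\setminus\{0\}$ choose $\gamma_\xi\in G(\Q)$ with last row $\xi$.

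By (\ref{norms}), the Cauchy-Schwarz inequality and the proof of Lemma \ref{mean}, replacing $V$ by $V^\flat$ changes $I(Y)$ by $O(q^{-1/2+\epsilon})$. Summation over $N(\Q)\backslash P(\Q)$ is an isometry, by Parseval's identity applied one column at a time, and it takes $W_F$ to $F$. Therefore
\begin{align}\label{fold}
I(Y)\ll\frac1Y\int_{\mathcal G_Y}\sum_{\xi\neq0}\big|\langle F[g],\Phi[\gamma_\xi g]\rangle\big|\,dg+q^{-1/2+\epsilon}
\end{align}
and
\begin{align}\label{phinorm}
\frac1Y\int_{\mathcal G_Y}\sum_{\xi\neq0}\|\Phi[\gamma_\xi g]\|^2dg\ll q^\epsilon .
\end{align}
The integrands are right $K_q$-invariant, so we may use representatives $g=(g_\infty,k)$ with $k_q=1$. The supports of the local functions show that $\Phi[\gamma_\xi g]=0$ unless $\xi$ belongs to
\begin{align}
\Xi(g)=\{\xi\in\Z^n:0<|\xi g_\infty|\le2\}.
\end{align}
For integer vectors with $\xi\eta=0$, define the subgroup
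\begin{align}
T(\xi,\eta)=\{1+s\eta\xi:s\in\F_q\}\subset GL_n(\F_q).
\end{align}

\begin{lemma}\label{thin}
There is a number $H=p^{O(1)}$ with the following property. For $\xi\in\Xi(g)$, the vector $\Phi[\gamma_\xi g]$ is a sum of vectors each of which is fixed by some $T(\xi,\eta)$, where $\eta$ is a primitive integer column and
\begin{align}\label{linked}
\xi\eta=0,\qquad\xi(k_pXk_p^{-1})\eta\equiv0\bmod p,\qquad|g_\infty^{-1}\eta|\le H.
\end{align}
\end{lemma}
\proof
It is enough to treat one term $V^\circ$ of the sum over $\ell$ defining $V^\flat$. The product of its local heights is at most some $H=p^{O(1)}$. Put
\begin{align*}
\Psi(g')=\sum_{\gamma_0\in N_r(\Q)\backslash GL_r(\Q)}V^\circ(\gamma_0g').
\end{align*}
The contribution of $V^\circ$ to $\Phi[\gamma_\xi g]$ is a sum of vectors $\Psi[\gamma g]$, where $\gamma\in G(\Q)$ has last row $\xi$. Suppose that one of them is non-zero. Then $\Psi(g')\ne0$ for some $g'\in\gamma gK_q$.

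Write $g'=uhc$ with $u\in U(\A)$, $h\in GL_r(\A)$ and $c$ in the product of the sets $\mathcal C$. Let $x=(u_{i,r+1})_{i\le r}$. By (\ref{decomp}), $\Psi(g')$ is a linear combination of sums
\begin{align}\label{inner}
\sum_{\gamma_0\in N_r(\Q)\backslash GL_r(\Q)}W_\Theta(\gamma_0h)\beta(e_r\gamma_0h)\psi(e_r\gamma_0x),
\end{align}
where $W_\Theta$ is the Whittaker function of an Eisenstein series $\Theta\in\tau$. At $p$ we use the decomposition of Lemma \ref{crude}. By Lemma \ref{howe}(iii), the constant terms of $\Theta$ then vanish at every $h'$ with $\beta(e_rh')\ne0$. So at these points $\Theta$ has the same Fourier expansion as a cusp form, namely the sum of $W_\Theta(\gamma_0h')$ over $N_r(\Q)\backslash P_r(\Q)$. Also $\beta(0)=0$. By Poisson summation, (\ref{inner}) equals
\begin{align}
\Theta(h)\sum_{y\in\Q^r}\beta(yh)\psi(yx)=\frac{\Theta(h)}{|\det h|}\sum_{z\in\Q^r}\widehat\beta\big(h^{-1}(x+z)\big).
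\end{align}
Choose $z$ giving a non-zero term, and let $\eta_0=(-z_1,\dots,-z_r,1,0,\dots,0)^T$. The column $cg'^{-1}\eta_0$ consists of $-h^{-1}(x+z)$ followed by $1,0,\dots,0$. So $\prod_v\|g_v'^{-1}\eta_0\|_v\le H$. Let $\eta$ be a primitive integer column proportional to $\gamma^{-1}\eta_0$. The product formula gives $|g_\infty^{-1}\eta|\le H$.

Since $r\le n-3$, the last two entries of $\eta_0$ vanish, and so do those of every $\gamma_0\eta_0$. In particular $\xi\eta=0$. Also $\gamma_0(1+s\eta_0e_n)\gamma_0^{-1}$ lies in $N$ and has zero superdiagonal. So $\Psi$ is left invariant under $1+s\eta_0e_n$ for $s\in\Q_q$. Conjugating by $\gamma$ shows that $\Psi[\gamma g]$ is fixed by $T(\xi,\eta)$.

Finally, $V_p(\gamma_0\gamma k_p)\neq0$ for some $\gamma_0$. Write $\gamma_0\gamma k_p=u'yk'$ in Iwasawa coordinates, with $e_nk'=\xi k_p$. The column $k'k_p^{-1}\eta$ is $p$-integral and proportional to $y^{-1}u'^{-1}\gamma_0\eta_0$, so its last two entries vanish. By Lemma \ref{howe}(i), only the last two entries of the row $e_nk'Xk'^{-1}$ can be non-zero modulo $p$. The product of this row and this column is $\xi k_pXk_p^{-1}\eta$, which gives the congruence in (\ref{linked}).
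\endproof

\section{Geometric side: Part 1}\label{part1}

Here we work in an arbitrary unitary representation of $GL_n(\F_q)$. Let $\mathcal P(\xi,\eta)$ be the projection onto the vectors fixed by $T(\xi,\eta)$. Let $\mathcal E_\eta$ be the projection onto the vectors fixed by
\begin{align}
U(\eta)=\{1+\eta\xi:\xi\in\F_q^n,\ \xi\eta=0\}.
\end{align}

\begin{lemma}\label{commute}
Any two projections $\mathcal P=\mathcal P(\xi,\eta)$ and $\mathcal P'=\mathcal P(\xi',\eta')$ satisfy $\|\mathcal P\mathcal P'-\mathcal P'\mathcal P\|\ll q^{-1/2}$.
\end{lemma}
\proof
If $\xi\eta'$ and $\xi'\eta$ both vanish in $\F_q$, the groups commute. If exactly one vanishes, they generate a Heisenberg group. In each of its irreducible representations of dimension $q$ we have $\|\mathcal P\mathcal P'\|=q^{-1/2}$, and the others have dimension $1$.

If neither vanishes, the two groups are the upper and lower unipotent subgroups of a copy of $SL_2(\F_q)$. Let $\mathcal P_0$ and $\mathcal P_1$ be the projections onto the invariants of this $SL_2$ and of its upper Borel subgroup. The Bruhat decomposition gives
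\begin{align*}
\mathcal P\mathcal P'\mathcal P=q^{-1}\mathcal P+(1-q^{-2})\mathcal P_0-(q^{-1}-q^{-2})\mathcal P_1 .
\end{align*}
Thus $\|\mathcal P'\mathcal P-\mathcal P_0\|^2=\|\mathcal P\mathcal P'\mathcal P-\mathcal P_0\|\ll q^{-1}$, and we conclude by taking adjoints.
\endproof

\begin{lemma}\label{trans}
Let $p\le B\le p^{O(1)}$, and let $X_0$ be a conjugate of $X$ over $\F_p$. Let $\Xi$ be a set of non-zero integer rows, and $\mathcal N$ a set of primitive integer columns, with all entries bounded by $B$. Suppose that each class modulo $p$ contains $O(p^{-n}|\Xi|)$ elements of $\Xi$. Call $\eta\in\mathcal N$ linked to $\xi$ if $\xi\eta=0$ and $\xi X_0\eta\equiv0\bmod p$. Let $\mathcal P_\xi$ be the projection onto the sum of the ranges of $\mathcal P(\xi,\eta)$ over $\eta$ linked to $\xi$. Then for every vector $\varphi$,
\begin{align}
\frac{1}{|\Xi|}\sum_{\xi\in\Xi}\|\mathcal P_\xi\varphi\|^2\ll p^{-\delta_1}\|\varphi\|^2+p^{O(1)}\sum_{\eta\in\mathcal N}\|\mathcal E_\eta\varphi\|^2 .
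\end{align}
\end{lemma}
\proof
Let $j$ be large in terms of $n$. Call $(\xi_1,\dots,\xi_j)\in\Xi^j$ {\it generic} if, modulo $p$, any $n$ of its members are independent and no non-zero quadratic form vanishes at $n(n+1)/2$ of them. Each condition is the non-vanishing of a non-zero polynomial of bounded degree. So the proportion of non-generic tuples is $O(1/p)$. In the first two steps we fix a generic tuple and any $\eta_i$ linked to $\xi_i$, and we put $c_{xy}=\xi_x\eta_y$.

{\it Step 1: excluding an alternating form.} For distinct indices $x,y,z$, let
\begin{align*}
\Delta_{xyz}=c_{xy}c_{yz}c_{zx}+c_{yx}c_{zy}c_{xz}.
\end{align*}
Colour $\{x,y,z\}$ red if one of these six factors vanishes. Otherwise colour it blue if $\Delta_{xyz}=0$ and green if $\Delta_{xyz}\ne0$. By Ramsey's theorem, after renumbering, all triples in $\{1,\dots,j_0\}$ have the same colour, where $j_0=n^2+6n+2$.

The colour is not red. Each $\eta_y$ is annihilated by fewer than $n$ of the $\xi_x$, so at most $nj_0(j_0-2)<\binom{j_0}{3}$ triples are red.

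Suppose that it is blue. Rescale $\eta_2,\dots,\eta_{j_0}$ by rational numbers so that $c_{1y}=-c_{y1}$. Then $\Delta_{1yz}=0$ gives $c_{yz}=-c_{zy}$. Define an alternating matrix $\Omega$ by $\xi_x\Omega\xi_y^T=c_{xy}$ for $x,y\le n$. Then $\Omega\xi_y^T=\eta_y$ for $y\le n$. The same holds for all $y\le j_0$, since $\xi_x\eta_y=-\xi_y\eta_x=\xi_x\Omega\xi_y^T$ for $x\le n$.

Now undo the rescaling, and scale $\Omega$ to be a primitive integer matrix. Then $\Omega\xi_y^T$ is an integer multiple of the primitive vector $\eta_y$, and so $\xi_yX_0\Omega\xi_y^T\equiv0\bmod p$. By genericity $X_0\Omega$ is alternating modulo $p$, that is, $X_0\Omega\equiv\Omega X_0^T$. Hence each $X_0^x\Omega(X_0^T)^y\equiv X_0^{x+y}\Omega$ is alternating. This means that $\Omega$ pairs $\xi X_0^x$ and $\xi X_0^y$ to zero, for all $\xi$, $x$ and $y$. Taking $\xi$ cyclic for $X_0$ gives $\Omega\equiv0\bmod p$, a contradiction. So the colour is green.

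{\it Step 2: generating $U(\eta_1)$.} For distinct indices up to $n$, the integers $c_{xy}$, $\Delta_{xyz}$ and $\det(\xi_1,\dots,\xi_n)$ are non-zero and of size $p^{O(1)}$. So they are units modulo $q$. Write $T_i=T(\xi_i,\eta_i)$. For $3\le z\le n$ put
\begin{align*}
\xi_z'=c_{z1}\xi_2-c_{21}\xi_z,\qquad\eta_z'=c_{z1}c_{2z}\eta_2+c_{21}c_{z2}\eta_z .
\end{align*}
Then $\xi_z'\eta_z'=\xi_z'\eta_1=0$ and $\xi_1\eta_z'=\Delta_{12z}$. The groups $T_2$ and $T_z$ generate a copy of $SL_2(\F_q)$, in which every element is a product of at most four elements of $T_2\cup T_z$. This copy contains $T(\xi_z',\eta_z')$. The commutators of elements of $T_1$ with elements of $T(\xi'_z,\eta'_z)$ make up $T(\xi'_z,\eta_1)$. Finally $\xi_1,\xi_3',\dots,\xi_n'$ is a basis of the annihilator of $\eta_1$ modulo $q$. So every element of $U(\eta_1)$ is a product of $O(1)$ elements of $T_1\cup\dots\cup T_n$.

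Let $\mathcal Q=\prod_{i\le j}\mathcal P(\xi_i,\eta_i)$. By Lemma \ref{commute}, $\|\mathcal Q\gamma-\mathcal Q\|\ll q^{-1/2}$ for $\gamma$ in any $T_i$. The same therefore holds for $\gamma\in U(\eta_1)$. Averaging over this group gives
\begin{align}\label{qbound}
\|\mathcal Q\varphi\|\le\|\mathcal E_{\eta_1}\varphi\|+O(q^{-1/2}\|\varphi\|).
\end{align}

{\it Step 3: conclusion.} For fixed $\xi$ the groups $T(\xi,\eta)$ commute. Ordering the $\eta$ linked to $\xi$, we have
\begin{align*}
\mathcal P_\xi=\sum_\eta\Big(\prod_{\eta'<\eta}(1-\mathcal P(\xi,\eta'))\Big)\mathcal P(\xi,\eta).
\end{align*}
Insert this into $\mathcal P_{\xi_1}\cdots\mathcal P_{\xi_j}$ for a generic tuple. There are $p^{O(1)}$ terms. In each of them, move the factors $\mathcal P(\xi_i,\eta_i)$ to the right by Lemma \ref{commute}, at a cost of $p^{O(1)}q^{-1/2}$, and apply (\ref{qbound}). For a non-generic tuple we bound the norm of the product by $1$. The operator $\mathcal T=|\Xi|^{-1}\sum_\xi\mathcal P_\xi$ therefore satisfies
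\begin{align*}
\|\mathcal T^j\varphi\|\ll p^{-1}\|\varphi\|+p^{O(1)}\sum_{\eta\in\mathcal N}\|\mathcal E_\eta\varphi\| .
\end{align*}
We have $0\le\mathcal T\le1$, and $x\le p^{-1/(2j)}+px^{2j}$ for $0\le x\le1$. Hence
\begin{align*}
\langle\mathcal T\varphi,\varphi\rangle\le p^{-1/(2j)}\|\varphi\|^2+p\|\mathcal T^j\varphi\|^2,
\end{align*}
and the lemma follows with $\delta_1=1/(2j)$.
\endproof

\section{Geometric side: Part 2}\label{part2}

We now prove (\ref{key}). Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $\Z^ng_\infty$, for $g\in\mathcal G_Y$. Their product has order $1/Y$. Call $g$ {\it good} if $\lambda_1\ge p^{-1/2}Y^{-1/n}$. For good $g$, let $\mathcal N(g)$ be the set of primitive $\eta$ with $|g_\infty^{-1}\eta|\le H$, and define $\mathcal P_\xi$ as in Lemma \ref{trans} with $X_0=k_pXk_p^{-1}$. For other $g$ put $\mathcal P_\xi=1$. In both cases $\mathcal P_\xi$ fixes $\Phi[\gamma_\xi g]$, by Lemma \ref{thin}. By (\ref{fold}), (\ref{phinorm}) and the Cauchy-Schwarz inequality, (\ref{key}) with $\delta_2=\delta_1/4$ is a consequence of

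\begin{lemma}
We have
\begin{align}\label{final}
\frac1Y\int_{\mathcal G_Y}\sum_{\xi\in\Xi(g)}\|\mathcal P_\xi F[g]\|^2dg\ll q^\epsilon p^{-\delta_1}.
\end{align}
\end{lemma}
\proof
$\bullet$ {\it Case 1: $g$ is not good.} Suppose that $\lambda_1$ has order $Y^{-1/n}/t$, where $t\ge p^{1/2}$. Then
\begin{align*}
|\Xi(g)|\ll\prod_i(1+\lambda_i^{-1})\ll Y+\lambda_1^{-(n-1)}\ll Yt^{n-1}.
\end{align*}
By Lemma \ref{mean}, the integral of $|F|^2$ over such $g$ is $\ll q^\epsilon t^{-n}$. Summing over dyadic $t$, the contribution to (\ref{final}) is $\ll q^\epsilon p^{-1/2}$.

$\bullet$ {\it Case 2: $g$ is good.} Since $Y\ge p^{n^2}$, we have $\lambda_n\ll p^{(n-1)/2}Y^{-1/n}\le p^{-2}$. Thus $|\Xi(g)|$ has order $Y$, and each class modulo $p$ contains $O(Y/p^n)$ of its elements. Choose the representative $g$ so that the rows of $g_\infty$ form a reduced basis. Then the entries of $\xi\in\Xi(g)$ are $O(1/\lambda_1)$, and those of $\eta\in\mathcal N(g)$ are $O(H)$. So Lemma \ref{trans} applies. With Lemma \ref{mean}, it bounds the contribution to (\ref{final}) by
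\begin{align}\label{last}
q^\epsilon p^{-\delta_1}+p^{O(1)}\int_{\mathcal G_Y}\ \sum_{\substack{\eta\text{ primitive}\\|g_\infty^{-1}\eta|\le H}}\|\mathcal E_\eta F[g]\|^2dg .
\end{align}

We unfold the last integral as in Lemma \ref{mean}, but along the opposite mirabolic subgroup $P'=\{g:ge_1^T=e_1^T\}$. Let $F'(g)$ be the average of $F(gu)$ over those $u\in K_q$ of the form $1+g_q^{-1}e_1^T\xi$ with $\xi g_q^{-1}e_1^T=0$. Let $\beta$ be the indicator function of the product of $\widehat\Z^n$ and the real ball of radius $H$. Since $|\det g|\le1$ on $\mathcal G_Y$, the integral in (\ref{last}) is at most
\begin{align}\label{dualrs}
\int_{P'(\Q)\backslash G(\A)}|F'(g)|^2\beta(g^{-1}e_1^T)|\det g|^{-1-\epsilon}dg .
\end{align}
The cusp form $F$ is also the sum of $W_F(\gamma g)$ over $N(\Q)\backslash P'(\Q)$. So $F'$ has the same expansion, with $W_q$ replaced by the corresponding average. The elements $g_qug_q^{-1}$ lie in $N$, and $\psi$ is trivial on them exactly when $|y_1/y_2|\le1$, in the notation of Lemma \ref{oldvec}. Hence the average equals $W_q$ where $|y_1/y_2|\le1$, and vanishes elsewhere.

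Thus (\ref{dualrs}) unfolds to an Euler product. The factor at $q$ is $\ll q^{-1+\epsilon}$, by (\ref{smallpiece}) and the analogue of (\ref{shift}) for $P'$. The product of the other factors is $\ll q^\epsilon H^{n+\epsilon}$, as in Lemma \ref{mean} for $\tilde\Pi$. So the second term of (\ref{last}) is $\ll p^{O(1)}q^{-1+\epsilon}\ll p^{-1}$. This proves (\ref{final}), and with it Theorem \ref{main}.
\endproof

\end{document}
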